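\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Br}{Br}

\title{Embeddings of affine space with irrational level sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We disprove the birational form of the Abhyankar--Sathaye conjecture. For every $n\geq 7$ we construct a polynomial in $n$ variables, without critical points, whose zero fiber is an affine space and whose other fibers are birational to the product of $\PP^4$ with a variety of general type. For $n\geq 9$ we also give examples where the other fibers are rationally connected but not stably rational.
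\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
One of the main questions of affine algebraic geometry is the {\em embedding problem}: in how many ways can $\A^{n-1}$ be embedded in $\A^n$ as a closed hypersurface? The Abhyankar--Sathaye conjecture asserts that a complex polynomial $f$ in $n$ variables whose zero scheme is isomorphic to $\A^{n-1}$ is a {\em coordinate}, that is, a component of an automorphism of $\A^n$. For $n=2$ this is the theorem of Abhyankar--Moh \cite{AM} and Suzuki \cite{suzuki}. For $n=3$ it was proved by Sathaye \cite{sathaye} when $f$ is linear in one variable, and by Kaliman \cite{kaliman} when the general fiber of $f$ is a plane. We refer to \cite{kraft,popov} for the history of the problem.

The conjecture predicts, in particular, that the other fibers of $f$ are affine spaces. We understand that a counterexample in four variables, detected by a singular fiber, has recently been announced \cite{OA}; we have not consulted that work and use nothing from it. Singularities of a special fiber say nothing about the birational type of the general one, so that the following much weaker question remains.

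\medskip
\noindent{\em If the zero scheme of a polynomial $f$ is an affine space, is the general fiber of $f$ rational? Is it at least stably rational, or rationally connected?}
\medskip

The answer would be positive if $f$ always became a coordinate after adding variables and applying a Cremona transformation. To the best of our knowledge, no example with an irrational general fiber was known. In this paper we show that all three properties can fail. Our results are as follows.
\begin{itemize}
\item For every $n\geq 7$ there is a polynomial $f$ on $\A^n$ without critical points such that $f^{-1}(0)\cong \A^{n-1}$ and every other fiber is birational to $W\times \PP^4$, where $W$ is a variety of general type of dimension $n-5$ (Theorem \ref{theo:gentype}).
\item For every $n\geq 7$ there is a cyclic cover of $\A^n$, branched along a hypersurface isomorphic to $\A^{n-1}$, that is not rationally connected (Corollary \ref{coro:cover}).
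\item For every $n\geq 9$ there is a polynomial $f$ on $\A^n$ without critical points such that $f^{-1}(0)\cong \A^{n-1}$ and every other fiber is rationally connected but not stably rational (Theorem \ref{theo:rc}).
\end{itemize}

It is easy to degenerate irrational varieties to an affine space. For instance, the surfaces
$$x+z^2+t^5=c\,x^{11}$$
are of general type for $c\neq 0$, and the surface with $c=0$ is a plane. The difficulty is to find a degeneration whose {\em total space} is an affine space. Here the total space is a Koras--Russell threefold \cite{KR}. It is $\A^1$-contractible by a theorem of Dubouloz and Fasel \cite{DF}, but it is not isomorphic to $\A^3$ \cite{KML}. We show that its product with $\A^4$ is isomorphic to $\A^7$. For this we regard it as a degeneration in a second way, with parameter $t$, and compare it with a degeneration that has the same special fiber and total space $\A^3$. A deformation to the normal cone then allows us to replace the constant $c$ by an arbitrary polynomial in new variables. For a suitable choice of this polynomial, the motivic obstruction of \cite{NiSh,NO} proves stable irrationality even when the fibers are rationally connected.

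The paper is organized as follows. Section \ref{sec:models} gives a criterion for two degenerations to have isomorphic cylinders, and Section \ref{sec:KR} applies it to Koras--Russell threefolds. In Section \ref{sec:poly} we construct the polynomials and prove the first two results. Section \ref{sec:rc} treats rationally connected fibers.

\medskip
\noindent{\bf Notations.} We work over $\C$, and fibers are taken in the sense of schemes. A variety is said to be rationally connected, or of general type, if this holds for a smooth projective birational model. For a ring $\Lambda$, we write $\mathfrak{sl}_2(\Lambda)$ for the set of $2\times 2$ matrices over $\Lambda$ of trace zero. Such a matrix $M$ satisfies $M^2=-\det M$.

\section{Stable isomorphisms of degenerations}\label{sec:models}
\subsection{Models}
By a {\em model} we mean a flat affine scheme $X$ of finite type over $\C[t]$. Its {\em special fiber} is the fiber over $t=0$, and we denote the complement of the special fiber by $X^{o}$. Morphisms of models are morphisms over $\C[t]$.

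\begin{lemm}\label{lemm:modt}
Let $\varphi\colon A\to B$ be a morphism of $\C[t]$-algebras without $t$-torsion that is bijective modulo $t$. Then it is bijective modulo $t^n$ for all $n>0$. If it also becomes bijective after inverting $t$, then it is bijective.
\end{lemm}
\begin{proof}
The first assertion follows by induction, since $t^iA/t^{i+1}A\cong A/tA$ and likewise for $B$. In the second assertion, injectivity is clear. For $b\in B$ we can write $t^nb=\varphi(a)$. Then $a\in t^nA$ by the first assertion, so that $b$ lies in the image.
\end{proof}

\subsection{The comparison theorem}
The next result is in the spirit of Asanuma's theorem that affine fibrations are stably vector bundles \cite{asanuma-fib}. The fibers of our models need not be affine spaces.

\begin{theo}\label{theo:compare}
Let $X$ and $Y$ be models. Let
$$\Phi\colon X^o\times \A^r\to Y^o\times \A^r$$
be an isomorphism over $\C[t,t^{-1}]$, and let $\sigma\colon X^o\to \A^r$ be a morphism. Assume that $\mathrm{pr}_1\circ\Phi\circ(\mathrm{id},\sigma)$ extends to a morphism $\iota\colon X\to Y$ that induces an isomorphism of the special fibers. Then $X\times \A^r$ is isomorphic to the total space of a vector bundle of rank $r$ on $Y$.
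\end{theo}
\begin{proof}
Set $A=\cO(Y)$ and $B=\cO(X)$. We use $\Phi$ to identify
$$A[1/t][U]=B[1/t][V],$$
where $U$ and $V$ are column vectors of $r$ variables. Replace $V$ by $V-\sigma$. Then every $a\in A$, written as a polynomial in $V$, has constant term $\iota^*a\in B$. Since $A$ is finitely generated, we can achieve that $A[U]\subset B[V]$ by dividing $V$ and multiplying $U$ by suitable powers of $t$. Choose $e\geq 0$ and a vector $P$ of polynomials over $A$ such that
$$t^eV=P(U).$$

We set $n=e+1$, $W=t^{-n}V$ and $C=B[W]$. Then $\Spec C\cong X\times \A^r$, and we will show that the inclusion $A\subset C$ makes $\Spec C$ a vector bundle over $Y$. Every $a\in A$ is congruent to $\iota^*a$ modulo $t^nC$. By Lemma \ref{lemm:modt}, applied to $\iota^*$, we therefore have an equality of $A$-algebras
\begin{equation}\label{eq:modtn}
C/t^nC=(A/t^nA)[W].
\end{equation}

By the same lemma, there is a vector $a\in A^r$ such that the constant term of $U-a\in B[V]^r$ is divisible by $t^{2n}$. Set $T=t^{-n}(U-a)$. This is a vector in $C^r$ whose constant term, and whose terms of degree at least two in $W$, are divisible by $t^n$. Hence
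\begin{equation}\label{eq:J}
T\equiv JW \mod t^nC
\end{equation}
for some $r\times r$ matrix $J$ over $A$.

Let $K$ be the Jacobian matrix of $P$ at $a$; its entries lie in $A$. Taylor expansion gives
$$t^{e+n}W=P(a+t^nT)\equiv P(a)+t^nKT \mod t^{2n}C.$$
Setting $W=0$, we find that $\iota^*P(a)$ is divisible by $t^{2n}$ in $B$. Thus $P(a)$ is divisible by $t^{2n}$ in $A$, and
\begin{equation}\label{eq:K}
KT\equiv t^eW \mod t^{e+1}C.
\end{equation}
It follows that $T'=t^{-e}KT$ lies in $C^r$ and is congruent to $W$ modulo $t$. Moreover, \eqref{eq:modtn}, \eqref{eq:J} and \eqref{eq:K} imply that $KJ=t^e(1+tS)$ for some matrix $S$ over $A$. Set $s=\det(1+tS)$. Then $K$ is invertible over $A[1/st]$.

By construction, $C[1/t]$ is the polynomial ring over $A[1/t]$ in the entries of $T$. The morphism from a polynomial ring over $A[1/s]$ to $C[1/s]$ defined by $T'$ is bijective modulo $t$, by \eqref{eq:modtn}. It is also bijective after inverting $t$, because $K$ becomes invertible. Thus it is bijective, by Lemma \ref{lemm:modt}. The open sets $t\neq 0$ and $s\neq 0$ cover $Y$, and on their intersection the coordinates $T$ and $T'$ differ by the linear transformation $t^{-e}K$. This concludes the proof.
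\end{proof}

\section{Cylinders over Koras--Russell threefolds}\label{sec:KR}
Fix an integer $d\geq 2$. For $b\in\{1,5\}$ we consider the model
$$R_b=\Spec \C[x,y,z,t]/(x^dy-x-z^2-t^b).$$
It is integral. It is also smooth over $\C[t]$, because the partial derivatives $x^d$ and $dx^{d-1}y-1$ have no common zero. The models $R_1$ and $R_5$ have the same special fiber. Solving for $t$, we see that $R_1\cong \A^3$, with coordinates $x,y,z$.

We set $v=x^{d-1}y-1$ and
$$M_b=\begin{pmatrix} z&-x\\ v&-z\end{pmatrix}\in \mathfrak{sl}_2(\cO(R_b)).$$
Then $\det M_b=t^b$, and the entries of $M_b$ generate the unit ideal.

\subsection{The complement of the special fiber}
Consider the family of affine quadrics
$$Q_b=\{(t,M)\in \Gm\times \mathfrak{sl}_2\,|\,\det M=t^b\}.$$
The following lemma is an instance of Danielewski's trick. A comparison of this kind over $t\neq 0$ was used by Dubouloz \cite{dubouloz} for the Koras--Russell cubic.

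\begin{lemm}\label{lemm:daniel}
There is an isomorphism $\rho_b\colon R_b^o\times \A^1\to Q_b\times \A^1$ over $\C[t,t^{-1}]$ whose restriction to $R_b^o\times\{0\}$ has the form $(M_b,\lambda_b)$, for some $\lambda_b\in \cO(R_b^o)$.
\end{lemm}
\begin{proof}
Write the points of $Q_b$ as matrices $\left(\begin{smallmatrix}p&-x\\q&-p\end{smallmatrix}\right)$ with $xq-p^2=t^b$, and set $D=\cO(Q_b)$. Let $u$ be the coordinate on $\A^1$. The formulas
$$p=z+xu,\qquad q=v+2zu+xu^2$$
define a morphism $R_b^o\times \A^1\to Q_b$ that equals $M_b$ for $u=0$. Substituting $z=p-xu$, we obtain
$$\cO(R_b^o\times \A^1)=D[u,y]/(x^{d-1}y-\varphi(u)),\qquad \varphi(u)=q+1-2pu+xu^2.$$
This ring is a domain, so that it is the subring $D[u][\varphi(u)/x^{d-1}]$ of $D[1/x][u]$.

Since $p^2\equiv -t^b$ modulo $x$, the element $p$ is invertible modulo $x^{d-1}$. By Hensel's lemma, there is an element $u_0\in D$ with $\varphi(u_0)\in x^{d-1}D$. We have
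$$\varphi(u)=\varphi(u_0)+(u-u_0)\bigl(-2p+x(u+u_0)\bigr),$$
and the last factor is invertible modulo $x^{d-1}$. Thus the ideals $(x^{d-1},\varphi(u))$ and $(x^{d-1},u-u_0)$ of $D[u]$ coincide. It follows that $\cO(R_b^o\times \A^1)$ is the polynomial ring over $D$ in the variable $(u-u_0)/x^{d-1}$.
\end{proof}

\subsection{Products of transvections}
The map $M\mapsto t^{-2}M$ is an isomorphism from $Q_5$ to $Q_1$. We will remove its poles by conjugating with a matrix that depends on the point.

Let $\Lambda$ be a $\C[t]$-algebra without $t$-torsion. For $\xi\in \Lambda^2$, let $N_\xi$ be the endomorphism $\eta\mapsto \det(\xi,\eta)\xi$ of $\Lambda^2$. A {\em transvection} is a matrix of the form $1+cN_\xi$ with $c\in \Lambda[1/t]$. The feature that matters for us is that $(c,\xi)\mapsto 1+cN_\xi$ is a morphism from $\A^3$ to $\SL_2$.

\begin{lemm}\label{lemm:conj}
Assume that $\Lambda$ is $t$-adically complete. Let $M$ and $M'$ be matrices in $\mathfrak{sl}_2(\Lambda)$ such that
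$$\det M=t^5,\qquad \det M'=t,\qquad M\equiv M' \mod t,$$
and such that the entries of $M$ generate the unit ideal. Then there is a product of transvections $g$ such that $g(t^{-2}M)g^{-1}=M'$.
\end{lemm}
\begin{proof}
We first make an observation. Let $L$ be a direct summand of $\Lambda^2$ of rank one, and let $N$ be an endomorphism of $\Lambda^2$ that vanishes on $L$ and has image in $L$. Then $1+cN$ is a product of transvections for every $c\in\Lambda[1/t]$. Indeed, the module $\mathrm{Hom}(\Lambda^2/L,L)$ is generated by the $N_\xi$ with $\xi\in L$, as one checks locally, and the product of any two of these vanishes.

The reduction of $M$ modulo $t$ has constant rank one and square zero. Its image is therefore a direct summand of rank one, equal to its kernel. Choose a complement, and lift it to a direct summand $P$ of $\Lambda^2$; this is possible because idempotent matrices lift. The maps
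$$\alpha,\alpha'\colon P\oplus P\to \Lambda^2,\qquad \alpha(\xi,\eta)=\xi+M\eta,\quad \alpha'(\xi,\eta)=\xi+M'\eta$$
are equal and bijective modulo $t$. Hence they are bijective, and
$$\alpha^{-1}M\alpha=\begin{pmatrix}0&-t^5\\1&0\end{pmatrix},\qquad \alpha'^{-1}M'\alpha'=\begin{pmatrix}0&-t\\1&0\end{pmatrix}.$$
With $h=\mathrm{diag}(t^{-1},t)$, we conclude that
$$\alpha'h\alpha^{-1}=(\alpha'h\alpha'^{-1})(\alpha'\alpha^{-1})$$
conjugates $t^{-2}M$ to $M'$.

The matrix $h$ is a product of elementary matrices over $\C[t,t^{-1}]$. Our observation, applied to $L=P$ and $L=M'P$, shows that the first factor is a product of transvections. The second factor is congruent to $1$ modulo $t$. Its determinant has a square root in $1+t\Lambda$, and dividing by this scalar does not change the action by conjugation. The resulting matrix lies in $\SL_2(\Lambda)$ and has an invertible upper left entry. It is thus a product of elementary matrices, and these are transvections.
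\end{proof}

\subsection{The cylinder is an affine space}
\begin{prop}\label{prop:cylinder}
For every $d\geq 2$, we have $R_5\times \A^4\cong \A^7$.
\end{prop}
\begin{proof}
Set $B=\cO(R_5)$ and let $\Lambda$ be its $t$-adic completion. Since $R_1$ is smooth over $\C[t]$, the identification of the special fibers lifts to a morphism of $\C[t]$-algebras $j\colon \cO(R_1)\to \Lambda$. We apply Lemma \ref{lemm:conj} to $M=M_5$ and $M'=j(M_1)$. This yields a morphism $\Gamma\colon \A^N\to \SL_2$ and a vector $\widehat{\theta}\in \Lambda[1/t]^N$ such that $\Gamma(\widehat\theta)$ conjugates $t^{-2}M_5$ to $j(M_1)$. We also set $\widehat{\kappa}=j(\lambda_1)-\lambda_5\in\Lambda[1/t]$.

For $(\theta,\kappa)\in \A^N\times\A^1$, consider the isomorphism
$$\psi_{\theta,\kappa}\colon Q_5\times \A^1\to Q_1\times \A^1,\qquad (M,\lambda)\mapsto \bigl(\Gamma(\theta)\,t^{-2}M\,\Gamma(\theta)^{-1},\ \lambda+\kappa\bigr),$$
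and set $\phi_{\theta,\kappa}=\rho_1^{-1}\circ \psi_{\theta,\kappa}\circ\rho_5$. This is an algebraic family of isomorphisms from $R_5^o\times \A^1$ to $R_1^o\times\A^1$ over $\C[t,t^{-1}]$. Pull back the coordinates $x,y,z$ of $R_1$ by $\phi_{\theta,\kappa}$ and restrict them to $R_5^o\times\{0\}$. We obtain three polynomials in $(\theta,\kappa)$ with coefficients in $B[1/t]$. By construction, their values at $(\widehat\theta,\widehat\kappa)$ are $j(x)$, $j(y)$ and $j(z)$.

The ring $B[1/t]$ is $t$-adically dense in $\Lambda[1/t]$. We can therefore choose a vector $(\theta,\kappa)$ with entries in $B[1/t]$ at which the values of these polynomials are congruent to $j(x)$, $j(y)$ and $j(z)$ modulo $t\Lambda$. These values lie in $B[1/t]\cap \Lambda=B$. They define a morphism of models $\iota\colon R_5\to R_1$ that is the identity on the special fibers.

Finally, we write $\theta$ and $\kappa$ as polynomials in $x,y,z$ with coefficients in $\C[t,t^{-1}]$, and we define an isomorphism
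$$\Phi\colon (R_5^o\times \A^1)\times \A^3\to (R_1^o\times \A^1)\times \A^3,\qquad (m,V)\mapsto \bigl(\phi_{\theta(V),\kappa(V)}(m),\,V\bigr).$$
Let $\sigma=(0,x,y,z)\colon R_5^o\to \A^1\times\A^3$. Then $\mathrm{pr}_1\circ \Phi\circ(\mathrm{id},\sigma)$ is the restriction of $\iota$ to $R_5^o$. By Theorem \ref{theo:compare}, the variety $R_5\times \A^4$ is a vector bundle over $R_1\cong \A^3$. This bundle is trivial by the Quillen--Suslin theorem \cite{quillen,suslin}.
\end{proof}

\begin{rema}
Some stabilization is necessary in Proposition \ref{prop:cylinder}, because $R_5$ is not isomorphic to $\A^3$ \cite{KML}. We have not tried to minimize the number of added variables.
\end{rema}

\section{Polynomials with irrational fibers}\label{sec:poly}
\subsection{Construction of the polynomials}
Let $\ell\geq 0$, let $w=(w_1,\ldots,w_\ell)$ be a tuple of variables, and let $\gamma\in\C[w]$ be non-zero. We denote by $W_{d,\gamma}$ the integral hypersurface in $\A^{\ell+3}$ defined by
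\begin{equation}\label{eq:W}
x+z^2+t^5=\gamma(w)\,x^d.
\end{equation}
The substitution
\begin{equation}\label{eq:scale}
(x,z,t)\mapsto(\mu^{10}x,\mu^5z,\mu^2t)
\end{equation}
multiplies $\gamma$ by $\mu^{10(d-1)}$. Thus $W_{d,c\gamma}\cong W_{d,\gamma}$ for every $c\in \C^{\times}$. The birational type of $W_{d,\gamma}$ is also defined for a non-zero rational function $\gamma$, and it only depends on $\gamma$ modulo $10(d-1)$-th powers.

\begin{prop}\label{prop:poly}
Let $d\geq 2$, let $\gamma\in \C[w_1,\ldots,w_\ell]$ be non-zero, and set $n=\ell+7$. There is a polynomial $f$ on $\A^n$ without critical points such that $f^{-1}(0)\cong \A^{n-1}$ and such that, for every $c\neq 0$, the fiber $f^{-1}(c)$ is integral and birational to $W_{d,\gamma}\times \PP^4$.
\end{prop}
\begin{proof}
By Proposition \ref{prop:cylinder}, we can regard the function $y$ on $R_5\times \A^4$ as a polynomial $f_0$ in seven variables $\beta=(\beta_1,\ldots,\beta_7)$. Its fiber over $c$ is the product of $\A^4$ with the surface $x+z^2+t^5=cx^d$. This surface is smooth, since a singular point would satisfy both $x=cx^d$ and $1=dcx^{d-1}$. Thus $f_0$ has no critical points. Its zero fiber $H$ is isomorphic to $\A^6$. After a translation, we may assume that $H$ contains the origin.

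Consider the polynomial $F(s,\beta)=f_0(s\beta)/s$, and set
$$f(w,\beta)=F(\gamma(w),\beta).$$
The differential of $f$ with respect to $\beta$ is the differential of $f_0$ at $\gamma(w)\beta$. Therefore $f$ has no critical points.

To identify the zero fiber we use, as in \cite{asanuma-lin}, that an extended Rees algebra does not depend on an embedding. The polynomial $F(0,\beta)$ is a non-zero linear form, so that $s$ is not a zero divisor in $\C[s,\beta]/(F)$. Inverting $s$ and using the coordinates $s\beta$, we identify this ring with the subring
$$\cO(H)[s,\mathfrak{m}/s]\subset \cO(H)[s,s^{-1}],$$
where $\mathfrak{m}$ is the ideal of the origin in $\cO(H)$. Write $\cO(H)=\C[u_1,\ldots,u_6]$ with $\mathfrak{m}=(u_1,\ldots,u_6)$. Then the subring is $\C[s,u_1/s,\ldots,u_6/s]$. Thus the zero scheme of $F$ is a trivial $\A^6$-bundle over the $s$-line. Pulling back by $\gamma$, we obtain $f^{-1}(0)\cong \A^\ell\times \A^6$.

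Now let $c\neq 0$. The locus in $f^{-1}(c)$ where $\gamma=0$ has dimension at most $n-2$, so that its complement is dense. In the coordinates $w$ and $\beta'=\gamma(w)\beta$, this complement is given by $f_0(\beta')=c\gamma(w)$ and $\gamma(w)\neq 0$. It is a dense open subset of $W_{d,c\gamma}\times\A^4$.
\end{proof}

\subsection{Fibers that dominate a variety of general type}
We will use the following result of Khovanskii \cite{khovanskii}. Let $P$ be a Laurent polynomial in $x_1,\ldots,x_m$ that is non-degenerate with respect to its Newton polytope $\Delta$, and assume that $\Delta$ has dimension $m$. Then for every interior lattice point $a$ of $\Delta$, the residue of
$$\frac{x^a}{P}\,\frac{dx_1}{x_1}\wedge\cdots\wedge\frac{dx_m}{x_m}$$
is a regular form of top degree on a smooth projective model of the hypersurface $P=0$. The non-degeneracy condition is automatic when the exponents in $P$ are affinely independent.

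\begin{lemm}\label{lemm:gentype}
Let $\ell\geq 0$, and set $e=15(\ell+1)$ and $\gamma=1+w_1^e+\ldots+w_\ell^e$. Then $W_{11,\gamma}$ is of general type.
\end{lemm}
\begin{proof}
The exponents of the monomials
$$z^2,\quad t^5,\quad x,\quad x^{11},\quad x^{11}w_1^e,\ \ldots,\ x^{11}w_\ell^e$$
in \eqref{eq:W} are the vertices of a simplex $\Delta$ of dimension $\ell+3$. With respect to these vertices, the exponent of $z\,t^jx^iw^{a}$ has barycentric coordinates
$$\frac12,\quad \frac j5,\quad \rho-\rho',\quad \rho'-\frac{a_1+\ldots+a_\ell}{e},\quad \frac{a_1}{e},\ \ldots,\ \frac{a_\ell}{e},$$
where $\rho=1/2-j/5$ and $\rho'=(i-\rho)/10$. For $(i,j)=(1,1)$, $(2,1)$ and $(1,2)$, the pair $(\rho,\rho')$ equals
$$(3/10,\,7/100),\qquad (3/10,\,17/100),\qquad (1/10,\,9/100),$$
respectively. In each case $\rho>\rho'>1/15$. Set $m=ztxw_1\cdots w_\ell$. It follows that the exponents of $m$, $xm$, $tm$ and $w_1m,\ldots,w_\ell m$ lie in the interior of $\Delta$.

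Hence $x$, $t$ and $w_1,\ldots,w_\ell$ are ratios of regular forms of top degree. They form a transcendence basis of the function field of $W_{11,\gamma}$, so that the canonical map is generically finite.
\end{proof}

\begin{theo}\label{theo:gentype}
For every $n\geq 7$ there exist a polynomial $f$ on $\A^n$ without critical points and a variety of general type $W$ of dimension $n-5$ such that $f^{-1}(0)\cong \A^{n-1}$ and $f^{-1}(c)$ is birational to $W\times\PP^4$ for every $c\neq 0$. In particular, the fibers $f^{-1}(c)$ with $c\neq0$ are neither stably rational nor rationally connected.
\end{theo}
\begin{proof}
Apply Proposition \ref{prop:poly} with $d=11$, $\ell=n-7$ and the polynomial $\gamma$ of Lemma \ref{lemm:gentype}.
\end{proof}

A cyclic cover of $\A^n$ branched along a coordinate hyperplane is again an affine space. For other embeddings of $\A^{n-1}$ the situation is very different.

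\begin{coro}\label{coro:cover}
For every $n\geq 7$ there is a closed hypersurface in $\A^n$, isomorphic to $\A^{n-1}$, such that the cyclic cover of degree $100$ branched along it is birational to the product of $\PP^5$ with a variety of general type.
\end{coro}
\begin{proof}
Let $f$ be the polynomial constructed for Theorem \ref{theo:gentype}. By the proof of Proposition \ref{prop:poly}, the cover $s^{100}=f$ is birational to the product of $\A^4$ with the hypersurface $x+z^2+t^5=s^{100}\gamma(w)x^{11}$. By \eqref{eq:scale}, this hypersurface is birational to $W_{11,\gamma}\times \PP^1$.
\end{proof}

\section{Rationally connected fibers}\label{sec:rc}
For $d=2$, the variety $W_{d,\gamma}$ is a conic bundle over the affine space with coordinates $t$ and $w$. It is therefore rationally connected \cite{GHS}. We will show that it need not be stably rational.

\subsection{The motivic obstruction}
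Let $K$ be the field of complex Puiseux series in a variable $\tau$, and let $\cO_K$ be its valuation ring. We write $[X]$ for the class of a complex variety $X$ in the free abelian group on stable birational types. We need the following special case of the obstruction of Nicaise and Shinder \cite{NiSh}, in the form given by Nicaise and Ottem in \cite[\S2.2]{NO}.

\begin{theo}[\cite{NiSh,NO}]\label{theo:vol}
Let $\cX$ be a flat projective $\cO_K$-scheme with smooth generic fiber. Assume that, Zariski-locally, $\cX$ admits a smooth morphism to one of the $\cO_K$-schemes $x_1x_2=\tau$ or $x_1x_2=\tau x_0$. Assume also that its special fiber has two irreducible components $E_1$ and $E_2$, with connected intersection. If $\cX_K$ is stably rational, then
$$[E_1]+[E_2]-[E_1\cap E_2]=[\Spec \C].$$
\end{theo}

To distinguish the terms in this formula, we will compare their generic fibers over a curve of genus one. An argument of this type appears in \cite{retract}. The fibers in question are generalized Ch\^atelet surfaces, and the next computation is classical.

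\begin{lemm}\label{lemm:chatelet}
Let $F$ be a field containing $\C$, and let $e\in F$ be a non-square. Then the surface $Z_e$ defined by $x+z^2+t^5=ex^2$ is not stably rational over $F$.
\end{lemm}
\begin{proof}
We may adjoin a fifth root of $e$, since $e$ remains a non-square in an extension of odd degree. The equation can be written as
$$z^2-e\Bigl(x-\frac1{2e}\Bigr)^2=P(t),\qquad P(t)=-t^5-\frac1{4e},$$
and $P$ now has five distinct roots $t_1,\ldots,t_5$ in $F$. Set $P_1=(t-t_1)(t-t_2)$. The quaternion class $\alpha=(e,P_1)$ in $\Br F(t)$ is ramified on $\PP^1_F$ precisely at $t_1$ and $t_2$. Over $F(Z_e)$ it equals $(e,P/P_1)$, which is unramified at these two points. Hence the image of $\alpha$ in $\Br F(Z_e)$ is unramified over $F$.

The kernel of $\Br F(t)\to \Br F(Z_e)$ is generated by the class $(e,P)$ of the generic conic, which is ramified at all five roots. Thus neither $\alpha$ nor $\alpha+(e,P)$ comes from $\Br F$, and the image of $\alpha$ is not constant. The unramified Brauer group of a stably rational variety is constant, and the lemma follows.
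\end{proof}

\subsection{A degeneration along a plane cubic}
\begin{prop}\label{prop:rc}
There is a non-zero polynomial $\gamma\in \C[w_1,w_2]$ such that the fourfold $W_{2,\gamma}$ is not stably rational.
\end{prop}
\begin{proof}
Take $d=2$, and choose a smooth projective compactification $Y$ of $R_5$ on which the function $y$ extends to a morphism $Y\to \PP^1$. The threefold $Y$ is rational. The generic fiber of $Y\to\PP^1$ is a geometrically rational surface, so that all fibers are connected. We write $\cO(a,b)$ for the pullback to $\PP^2\times Y$ of the line bundle of bidegree $(a,b)$ on $\PP^2\times \PP^1$.

Let $F_1$, $F_2$ and $F_0$ be general sections of $\cO(3,0)$, $\cO(1,1)$ and $\cO(4,1)$, respectively, and let $\cX$ be the hypersurface
$$F_1F_2=\tau F_0$$
in $(\PP^2\times Y)_{\cO_K}$. By Bertini's theorem, the divisor $F_0F_1F_2=0$ has strict normal crossings. Therefore $\cX$ has the local form required in Theorem \ref{theo:vol}, and $\cX_K$ is smooth. Let $S\subset \PP^2$ be the smooth cubic defined by $F_1$. The strata of the special fiber are the following.
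\begin{itemize}
\item The component $E_1=S\times Y$ is stably birational to $S$.
\item The component $E_2$ defined by $F_2$ is a projective bundle over $Y$, and is rational.
\item The intersection $E_{12}$ is the fiber product $S\times_{\PP^1}Y$, where $e\colon S\to\PP^1$ is the projection from a general point of $\PP^2$. It is smooth and connected. Its generic fiber over $S$ is birational to the surface $Z_e$ over $\C(S)$.
\end{itemize}

Suppose that $\cX_K$ is stably rational. By Theorem \ref{theo:vol}, there is a birational map $E_{12}\times \PP^a\dashrightarrow S\times\PP^b$. On both sides the general fibers over $S$ are rational, and $S$ has genus one. Hence this map and its inverse preserve the fibrations, and the map lies over an automorphism of $S$. It follows that $Z_e$ is stably rational over $\C(S)$. But the function $e$ has degree $3$, so that it is not a square in $\C(S)$. This contradicts Lemma \ref{lemm:chatelet}.

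Thus $\cX_K$ is not stably rational. It is smooth with connected fibers over $Y_K$, and hence integral. On a dense open subset, its equation has the form $y=\gamma(w_1,w_2)$ for a non-zero rational function $\gamma$ over $K$. Therefore $\cX_K$ is birational to the hypersurface \eqref{eq:W} with $d=2$. The field $K$ is algebraically closed of characteristic zero and has the cardinality of $\C$, so that it is isomorphic to $\C$. Transporting the coefficients of $\gamma$, we obtain a function $\gamma\in \C(w_1,w_2)^{\times}$ such that $W_{2,\gamma}$ is not stably rational. By \eqref{eq:scale}, we may multiply $\gamma$ by a tenth power to make it a polynomial.
\end{proof}

\begin{theo}\label{theo:rc}
For every $n\geq 9$ there is a polynomial $f$ on $\A^n$ without critical points such that $f^{-1}(0)\cong \A^{n-1}$ and such that, for every $c\neq 0$, the fiber $f^{-1}(c)$ is rationally connected but not stably rational.
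\end{theo}
\begin{proof}
Regard the polynomial $\gamma$ of Proposition \ref{prop:rc} as a polynomial in $n-7$ variables, and apply Proposition \ref{prop:poly} with $d=2$.
\end{proof}

\begin{rema}
Our construction does not address the dimensions $3\leq n\leq 6$. Moreover, all the fibers that it produces are ruled. We do not know whether the general fiber of a polynomial with zero fiber $\A^{n-1}$ is always uniruled.
\end{rema}

\end{document}
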